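\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title[The M\"obius function and restricted coefficients]{The M\"obius function of polynomials with restricted coefficients in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite field $\FF_q$ of characteristic two and a set $S\subseteq\FF_q$ with at least two elements. We prove that the M\"obius function has mean $o(1)$, as $n\to\infty$, on the monic polynomials of degree $n$ whose other coefficients lie in $S$. The only exception is the obvious one, in which $S$ lies in a subfield of index two. The Fourier method requires $|S|>q^{3/4}$, whereas our sets may be arbitrarily thin.

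The proof applies to more general independent coefficients. It also gives cancellation on the binary polynomials with any given positive proportion of nonzero coefficients and of zero coefficients, and in every short interval of length $q^{\varepsilon n}$.
\end{abstract}

\maketitle

\section{Introduction}
The arithmetic of numbers with restricted digits was studied systematically by Erd\H{o}s, Mauduit and S\'ark\"ozy \cite{EMS}. One expects that, apart from congruence obstructions, such numbers factor as typical numbers do. This is accessible when few digits are forbidden: Maynard \cite{Maynard} proved that infinitely many primes miss any given decimal digit. Very little is known when few digits are allowed.

Over a fixed finite field $\FF_q$, the corresponding object is the random polynomial
\begin{equation}\label{eq:model}
 f=T^n+\sum_{j=0}^{n-1}\zeta_jT^j ,
\end{equation}
whose coefficients $\zeta_j$ are independent and have a common law with support $S\subseteq\FF_q$. Porritt \cite{PorrittDigits} counted the irreducible polynomials with coefficients in $S$ when at most $\sqrt q/2$ digits are forbidden; see \cite{ArevaloLalin,Moses} for related results. For small $S$, what is understood is the part of the factorization that is governed by small primes. He, Pham and Xu \cite{HPX} showed that the factors of low degree behave as in the uniform model, and Bazlov \cite{Bazlov} found the probability that $f$ is squarefree. Both works allow any law that is not supported on a proper affine subspace of $\FF_q$. He, Pham and Xu ask which other statistics of the factorization are universal, and they name the total number of factors among the open cases \cite[\S1.3]{HPX}.

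The parity of the number of factors is recorded by the M\"obius function $\mu$, and it is the classical example of a statistic that small primes do not detect. Thus the basic question is whether
\begin{equation}\label{eq:question}
 \EE\,\mu(f)\to0,\qquad n\to\infty .
\end{equation}
The standard approach combines Parseval's identity with the bound of about $q^{3n/4}$ for exponential sums of $\mu$, due to Bienvenu and L\^e \cite{BienvenuLe} and to Porritt \cite{PorrittMobius}. It can succeed only if $|S|>q^{3/4}$. Apart from cases that reduce to a subfield, we know of no case of \eqref{eq:question} with $|S|\le\sqrt q$ in the literature.

There is one obvious obstruction. If $q$ is a square and $S\subseteq\FF_{\sqrt q}$, then $\mu(f)=(-1)^n$ for every squarefree $f$, because an irreducible polynomial of degree $e$ over $\FF_{\sqrt q}$ has $\gcd(e,2)$ factors over $\FF_q$. We settle the question in characteristic two by showing that there is no other obstruction.

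\begin{theorem}\label{thm:digits}
Let $q$ be a power of $2$ and let $\nu$ be a probability measure on $\FF_q$ whose support $S$ has at least two elements. If $q$ is a square, assume that $S\not\subseteq\FF_{\sqrt q}$. Let $f$ be as in \eqref{eq:model}, with independent coefficients of law $\nu$. Then
\[
 \EE\,\mu(f)\ll e^{-c\sqrt{\log n}},
\]
where $c>0$ and the implied constant depend only on $q$ and $\nu$.
\end{theorem}

For example, we may take $q=2^{100}$ and $S=\{0,\alpha\}$, with $\alpha$ a generator of the field. Then $f$ ranges over only $X^{1/100}$ of the $X=q^n$ monic polynomials of degree $n$.

Over $\FF_2$, the natural way to restrict the digits is to prescribe how many of them are nonzero. Swan \cite{Swan} determined $\mu$ on trinomials, where it obeys simple congruence rules. For any positive proportion of nonzero coefficients, no bias remains.

\begin{theorem}\label{thm:weight}
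Let $\delta>0$, let $\delta n\le w\le(1-\delta)n$, and let $\mathcal B_{n,w}$ be the set of polynomials of degree $n$ over $\FF_2$ with exactly $w$ nonzero non-leading coefficients. Then
\[
 \sum_{f\in\mathcal B_{n,w}}\mu(f)\ll\binom nw e^{-c\sqrt{\log n}},
\]
where $c>0$ and the implied constant depend only on $\delta$.
\end{theorem}

Short intervals are another family of thin sets that is defined by conditions on the coefficients. The Riemann hypothesis for curves gives cancellation of $\mu$ in intervals of length $q^{(1/2+\varepsilon)n}$. Sawin \cite{Sawin} treats shorter intervals when $q$ is large in terms of $n$, and Sawin and Shusterman \cite{SS} do so for fixed odd $q$ that is large in terms of the characteristic. We reach every positive exponent over every field of characteristic two, including $\FF_2$.

\begin{theorem}\label{thm:intervals}
Let $q$ be a power of $2$, let $\varepsilon>0$, and let $\varepsilon n\le h\le n$. For every monic $f_0\in\FF_q[T]$ of degree $n$,
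\[
 \sum_{\deg g<h}\mu(f_0+g)\ll q^h e^{-c\sqrt{\log n}},
\]
where $c>0$ and the implied constant depend only on $q$ and $\varepsilon$.
\end{theorem}

The proofs start from the formula of Stickelberger and Swan, which expresses $\mu$ as a character of the discriminant. Following Conrad, Conrad and Gross \cite{CCG} and Sawin and Shusterman \cite{SS}, we vary $f$ while keeping its derivative fixed. In characteristic two this turns $\mu$ into a Kloosterman phase, summed over an affine space that is far too small for the Weil bound. We estimate such sums by a rank argument. In odd characteristic one meets a multiplicative character instead, and our method does not apply.

All three theorems follow from one statement about independent coefficients, Proposition~\ref{prop:general}. We deduce them from it in \S\ref{sec:main}.

\section{M\"obius sums for general measures}
\subsection{Discriminants in characteristic two}
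Throughout, $q=2^r$ and $k$ is an algebraic closure of $\FF_q$. The \emph{degree} of $\gamma\in k$ is its degree over $\FF_2$. We put $\mu(\lambda f)=\mu(f)$ for $\lambda\in\FF_q^\times$. The Hasse derivatives of $f$ are defined by $f(T+X)=\sum_i f^{[i]}(T)X^i$. If $f=\sum_j\zeta_jT^j$, then
\begin{equation}\label{eq:hasse}
 f'=\sum_{j\text{ odd}}\zeta_jT^{j-1},\qquad
 f^{[2]}=\sum_{j\equiv2,3\ (4)}\zeta_jT^{j-2},\qquad
 f^{[3]}=\sum_{j\equiv3\ (4)}\zeta_jT^{j-3}.
\end{equation}
In particular $f'$ is a square, and a root $\gamma$ of $f'$ has multiplicity exactly two if and only if $f^{[3]}(\gamma)\neq0$.

If $K$ is a finite product of finite fields of characteristic two, we write $\Tr\colon K\to\FF_2$ for the trace. Inverses in $K$, and inverses of $k$-valued functions, are taken componentwise, with the convention $1/0=0$.

Let $\OO$ be the ring of integers of the unramified extension of $\mathbb Q_2$ with residue field $\FF_q$. On the group of those $x\in\OO^\times$ whose square roots lie in an unramified extension, define $\chi(x)=\operatorname{Frob}_q(\sqrt x)/\sqrt x$. This character is trivial on squares. Since $(1+2y)^2=1+4(y^2+y)$, we have
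\begin{equation}\label{eq:chi}
 \chi(1+4x)=(-1)^{\Tr\bar x},\qquad x\in\OO,
\end{equation}
where $\bar x\in\FF_q$ is the residue of $x$; moreover, every element of $1+8\OO$ is a square. Let $f\in\FF_q[T]$ be squarefree of degree $n$ and let $F\in\OO[T]$ be a lift of the same degree. Frobenius permutes the roots of $F$ with sign $(-1)^n\mu(f)$. This gives the formula of Stickelberger and Swan \cite{Swan}:
\begin{equation}\label{eq:swan}
 \mu(f)=(-1)^n\chi(\disc F).
\end{equation}

\subsection{Main technical result}
\begin{proposition}\label{prop:general}
Let $0<\varepsilon,\eta\le1/2$. Let $n$ be odd and let $f=\sum_{j=0}^n\zeta_jT^j$, where the $\zeta_j$ are independent random elements of $\FF_q$ and $\zeta_n$ is a nonzero constant. Assume that
\begin{enumerate}[label=\textup{(\ref*{prop:general}.\arabic*)}]
\item\label{cond:atoms} for some $a\in\FF_q$ and all $3\le j\le\varepsilon n$, both $\PP(\zeta_j=a)$ and $\PP(\zeta_j=a+1)$ are at least $\eta$, and
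\item\label{cond:field} for every automorphism $\sigma\ne1$ of $\FF_q$, the probability that $\sigma(\zeta_j)=\zeta_j$ for all odd $j$ is at most $1/n$.
\end{enumerate}
Then, for every event $\WW$ that depends only on the multiset of the coefficients,
\begin{equation}\label{eq:general}
 \EE\bigl(\mu(f)\mathbf 1_{\WW}\bigr)\ll e^{-c\sqrt{\log n}}\,\PP(\WW)+n^{-3/5},
\end{equation}
where $c>0$ and the implied constant depend only on $q$, $\varepsilon$ and $\eta$.
\end{proposition}

The proof, in \S\ref{sec:proofgeneral}, has two ingredients. The first is an explicit formula for $\mu$ along translates by eighth powers. The idea of studying such translates through a $2$-adic lift is taken from \cite{CCG}.

\begin{lemma}\label{lem:formula}
Let $f\in\FF_q[T]$ have odd degree $n$, and write $f'=EQ^2$, with $Q$ monic, squarefree and prime to $E$. Put
\[
 K=\FF_q[T]/(Q),\qquad \kappa=(f^{[2]})^3/(f^{[3]})^2\in K .
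\]
For $g\in\FF_q[T]$ with $8\deg g<n$ and $\gcd(f+g^8,Q)=1$, the number
\[
 \mu(f+g^8)\,(-1)^{\Tr(\kappa/(f+g^8))}
\]
depends only on the class of $g$ modulo $E$.
\end{lemma}

The second is an estimate for Kloosterman sums over small affine spaces. Its only hypothesis on the space is that a certain set of $o(N)$ linear forms is nearly independent.

\begin{proposition}\label{prop:kloosterman}
Let $K$ be a finite product of finite fields of characteristic two. Assume that $N=\dim_{\FF_2}K$ exceeds a suitable absolute constant and that each factor has degree at least $3\log_2N$ over $\FF_2$. Let $Z$ be the set of the $N$ ring homomorphisms $K\to k$, and let $G$ be an integer with $(\log N)^{1/3}\le G\le(\log N)^{2/3}$.

Then there is a nonempty set $Y\subseteq Z$, depending only on $K$ and $G$, with $|Y|\ll GN/\log N$ and with the following property. Let $U$ be a finite affine space over $\FF_2$, let $\ell\colon U\to K$ be an affine map, and let $\kappa\in K^\times$. If the linear parts of the functions $z\circ\ell$, $z\in Y$, span a $k$-vector space of dimension at least $|Y|-2^{-3G}N$, then
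\[
 \sum_{x\in U}(-1)^{\Tr(\kappa/\ell(x))}\ll2^{-G}|U| .
\]
The implied constants are absolute.
\end{proposition}

\section{General measures}
\subsection{Proof of Lemma~\ref{lem:formula}}
Whether $f+g^8$ is prime to $E$ depends only on $g\bmod E$. If it is not, then $\mu(f+g^8)=0$. So assume that it is; then $f+g^8$ is squarefree.

Lift $f$ and $g$ to polynomials $F$ and $\tilde g$ over $\OO$ of the same degrees. As $n$ is odd, the leading coefficient of $F'$ is a unit. Since $(F+\tilde g^8)'\equiv F'\pmod 8$, the expression of the discriminant as a resultant shows that, modulo $8$ and up to a unit independent of $g$, the discriminant of $F+\tilde g^8$ equals the norm of $F+\tilde g^8$ from $\OO[T]/(F')$ to $\OO$. By Hensel's lemma,
\[
 \OO[T]/(F')=\OO[T]/(\tilde E)\times\OO[T]/(H),
\]
where $\tilde E$ lifts $E$ and $H$ is a monic lift of $Q^2$. We use the congruence
\begin{equation}\label{eq:fourth}
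 (x+2y)^4\equiv x^4\pmod 8,
\end{equation}
which holds in any commutative ring. It shows that the norm from the first factor depends, modulo $8$, only on $g\bmod E$.

To compute the norm from the second factor, pass to an unramified extension whose residue field contains the roots $\gamma$ of $Q$. There $H=\prod_\gamma H_\gamma$. Fix $\gamma$, let $\tilde\gamma$ be its Teichm\"uller lift, and write
\[
 X=T-\tilde\gamma,\qquad H_\gamma=X^2+2vX+2w,\qquad F=\sum_iF_iX^i .
\]
Modulo $(H_\gamma,4)$ we have $X^2\equiv2vX+2w$, $X^3\equiv2wX$ and $X^4\equiv0$. Hence
\[
 0\equiv F'\equiv(F_1+2wF_3)+2(F_2+vF_3)X ,
\]
that is, $F_1+2wF_3\equiv0\pmod4$ and $v\equiv F_2/F_3\pmod2$. So if $F\equiv\alpha+\beta X\pmod{H_\gamma}$, then
\[
 \beta\equiv F_1+2vF_2+2wF_3\equiv2vF_2\pmod 4 .
\]
Also $\tilde g^2\equiv\tilde g(\tilde\gamma)^2$ modulo $(H_\gamma,2)$, and so $\tilde g^8\equiv\tilde g(\tilde\gamma)^8$ modulo $(H_\gamma,8)$, by \eqref{eq:fourth}. The element $y_\gamma=\alpha+\tilde g(\tilde\gamma)^8$ is a unit with residue $(f+g^8)(\gamma)$. Modulo $8$, the norm of $F+\tilde g^8$ from the quotient by $H_\gamma$ is therefore
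\[
 y_\gamma^2-2v\beta y_\gamma+2w\beta^2\equiv y_\gamma^2\Bigl(1+4\frac{F_2^3}{F_3^2\,y_\gamma}\Bigr).
\]
Frobenius permutes the $y_\gamma$, so their product lies in $\OO$. Multiplying over $\gamma$, we find that the norm from $\OO[T]/(H)$ is a square times $1+4x$, where $\bar x=\sum_\gamma\kappa(\gamma)/(f+g^8)(\gamma)$. The lemma follows on applying \eqref{eq:chi} and \eqref{eq:swan} to the ratio of the discriminants for two values of $g$ that are congruent modulo $E$.
\qed

\subsection{Weighted degrees}
The number of points at which a function does not vanish is the rank of multiplication by that function. We shall bound such ranks from below by means of a degree filtration, in the spirit of Smolensky's dimension argument \cite{Smolensky}. We also use the observation of Nawaz, Gong and Gupta \cite{NGG} that dividing a power of $x$ by $x^{2^j}$ raises its algebraic degree by no more than the length of a run of zeros in the binary exponent.

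Let $U$ be an affine space of dimension $m$ over $\FF_2$. Let $A$ be the algebra of all functions $U\to k$, and let $\LL\subseteq A$ be the $(m+1)$-dimensional space of affine functions. It generates $A$, and it is closed under squaring.

Fix a subspace $V\subseteq\LL$ that contains the constants. For $L\in\LL$ put $\wt(L)=2$ if $L\in V$, and $\wt(L)=3$ otherwise. Let $A_s$ be the span of the products of elements of $\LL$ of total weight at most $s$. The \emph{degree} of an element of $A$ is the least $s$ for which it lies in $A_s$.

Call a basis $1,y_1,\dots,y_m$ of $\LL$ \emph{adapted} if it contains a basis of $V$. For such a basis, the squarefree monomials in the $y_i$ of weight at most $s$ form a basis of $A_s$. Indeed, they span $A_s$, because rewriting $y_i^2$ as an element of $\LL$ lowers the weight. They are independent, because there are $2^m$ squarefree monomials in all and these span $A$. If we divide the $y_i$ into groups, then $A$, as a filtered vector space, is the tensor product of the spans of the squarefree monomials in each group. We regard an operator on one of these factors as an operator on $A$.

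A linear operator on $A$ has \emph{degree at most $D$} if it maps $A_s$ into $A_{s+D}$ for all $s$. It is \emph{$(D,\rho)$-small} if it is the sum of an operator of degree at most $D$ and an operator of rank at most $\rho|U|$. The sum of a $(D,\rho)$-small and a $(D,\rho')$-small operator is $(D,\rho+\rho')$-small. We identify a function with the operator of multiplication by it.

\begin{lemma}\label{lem:small}
Let $L\in\LL$, $t\ge1$ and $D\ge\sum_{j=0}^{t-1}\wt(L^{2^j})$. Then $1/L$ is $(D,2^{1-t})$-small.
\end{lemma}

\begin{proof}
Let $s\le t$ be maximal such that $1,L,L^2,L^4,\dots,L^{2^{s-1}}$ are linearly independent, and let $W$ be their span. By Gaussian elimination, $W$ has a basis $1,y_1,\dots,y_s$ that contains a basis of $W\cap V$ and in which $y_i$ has degree $2^{i-1}$ as a polynomial in $L$. Extend it to an adapted basis of $\LL$. We have
\[
 \sum_{i=1}^s\wt(y_i)=3s-(\dim (W\cap V)-1)\le\sum_{j=0}^{s-1}\wt(L^{2^j})\le D .
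\]
So every operator on the span $M$ of the squarefree monomials in $y_1,\dots,y_s$ has degree at most $D$. These $2^s$ monomials are polynomials in $L$ of degree less than $2^s$, so the powers $L^e$, $0\le e<2^s$, form a basis of $M$.

If $s<t$, then $L^{2^s}\in W$, so $M$ is the algebra $k[L]$. It contains $1/L$, which therefore acts on the factor $M$ alone and has degree at most $D$. If $s=t$, consider the operator on $M$ that kills $1$ and $L$ and sends $L^e$ to $L^{e-1}$ for $e\ge2$. It agrees with $1/L$ on a subspace of $A$ of codimension $2^{1-t}|U|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:kloosterman}}
For $z\in Z$, write $z+1$ for the homomorphism $x\mapsto z(x)^2$. This arranges $Z$ in cycles, one for each factor of $K$, and each of length at least $3\log_2N$. Put $L_z=z\circ\ell$, so that $L_{z+1}=L_z^2$, and
\[
 \varphi=\Tr(\kappa/\ell)=\sum_{z\in Z}\frac{z(\kappa)}{L_z}.
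\]
The function $\varphi$ takes values in $\FF_2$. Hence it suffices to prove that
\begin{equation}\label{eq:rank}
 \operatorname{rank}(\varphi+\lambda)\ge\bigl(\tfrac12-O(2^{-G})\bigr)|U|\qquad\text{for }\lambda=0,1 .
\end{equation}
We shall choose the weights so that a few terms of $\varphi$, which act on separate tensor factors, raise degrees by more than all the other terms do.

\medskip\noindent\emph{Step 1: the set $Y$ and the weights.}
Put
\[
 t=\lceil\log_2N\rceil+G,\quad D=3t-6G,\quad u=\Bigl\lceil\frac t2\Bigr\rceil-G+1,\quad
 b=\Bigl\lfloor\frac t{12G}\Bigr\rfloor,\quad R=\Bigl\lceil\frac N{t^2}\Bigr\rceil .
\]
As $N$ is large, we have $b\geq1$, $2^G\ge t^4$, and
\begin{equation}\label{eq:u}
 2u\le t,\qquad 6u-3>D,\qquad 2^{2u}\le2^{4-G}N .
\end{equation}
Every cycle has length at least $2t+1$, so $Z$ contains at least $N/(4t+2)$ disjoint arcs $[z-t,z+t]$. Choose $R$ of them and call them \emph{blocks}. We call $z$ the \emph{centre} of the block and $[z-u,z+u]$ its \emph{core}. Mark at most $2N/b$ elements of $Z$ in such a way that any $b$ consecutive elements include a marked one. Call an element \emph{light} if it is marked and lies in no core. Let $Y$ consist of the light elements and the elements of the blocks. Then $|Y|\le2N/b+(2t+1)R\ll GN/\log N$.

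Let $V$ be spanned by $1$ and the $L_z$ with $z$ light. Successive cores are separated by at least $2t-2u\ge t$ elements. So an arc of $t$ elements that contains no centre contains $t-u\ge6Gb$ consecutive elements outside the cores, and hence at least $6G$ light elements. Therefore
\begin{equation}\label{eq:arc}
 \sum_{j=0}^{t-1}\wt(L_{z+j})\le D\qquad\text{if $[z,z+t-1]$ contains no centre.}
\end{equation}

Run through $Y$, taking the light elements first, and keep $L_z$ if it is not in the span of $1$ and the functions kept so far. By hypothesis, at most $2^{-3G}N$ functions are rejected. Extend $1$ and the functions that are kept to an adapted basis of $\LL$. Call a block \emph{good} if all of its functions are kept, and \emph{bad} otherwise. There are at most $2^{-3G}N\le R/2$ bad blocks. In a good block, the functions of the core have weight $3$.

\medskip\noindent\emph{Step 2: the small terms.}
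If $[z,z+t-1]$ contains no centre, then $1/L_z$ is $(D,2^{1-t})$-small, by \eqref{eq:arc} and Lemma~\ref{lem:small}. There are at most $t2^{-3G}N$ elements $z$ for which this arc contains the centre of a bad block. For these we apply Lemma~\ref{lem:small} with $t-2G$ in place of $t$, and find that $1/L_z$ is $(D,2^{1-t+2G})$-small.

Now fix a good block and label its elements $-t,\dots,t$. Write $\kappa_j\neq0$ for the coefficient of $1/L_j$ in $\varphi$. It remains to treat the terms with $-t<j\le0$. Let $M$ be the tensor factor of $A$ spanned by the monomials $L^e=\prod_iL_i^{e_i}$, $e\in\{0,1\}^{[-t,t]}$. For $j\le i\le t$, let $C_{j,i}$ be the operator on $M$ that makes the substitution
\[
 (e_j,\dots,e_{i-1},e_i)=(0,\dots,0,1)\ \longmapsto\ (1,\dots,1,0)
\]
and kills the monomials that do not have the pattern on the left. If $e$ has a $1$ in $(j,t]$, then
\[
 L^e/L_j=\sum_{i=j}^tC_{j,i}L^e .
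\]
Indeed, $L_i/L_j=L_j\cdots L_{i-1}$ wherever $L_j\neq0$, and both sides vanish wherever $L_j=0$. Thus $1/L_j$ differs from $\sum_iC_{j,i}$ by an operator of rank at most $2^{-t}|U|$. If $i\le0$, then $C_{j,i}$ has degree at most $D$, by \eqref{eq:arc} for the arc $[-t,-1]$. What is left of the terms with $-t<j\leq 0$ is
\[
 \theta=\sum_{-t<j\le0<i\le t}\kappa_jC_{j,i}.
\]
The ranks that we have discarded, over all $z\in Z$, add up to at most
\[
 \bigl(N2^{1-t}+t2^{-3G}N2^{1-t+2G}\bigr)|U|\ll2^{-G}|U| .
\]
So, writing $\theta_\beta$ for the operator attached to the good block $\beta$, we have shown that
\begin{equation}\label{eq:decomp}
 \varphi-\sum_\beta\theta_\beta\quad\text{is $(D,O(2^{-G}))$-small.}
\end{equation}

\medskip\noindent\emph{Step 3: a normal form for one block.}
Write $M=M^0\oplus M^1$ according to the value of $e_0$. The operator $\theta$ maps $M^0$ to $M^1$ and kills $M^1$. Order the monomials of each summand by increasing degree. We may rescale a basis vector, or add to it a multiple of an earlier one. After such changes, the basis vectors of degree at most $s$ still span $M\cap A_s$ for each $s$. By Gaussian elimination, these changes bring $\theta$ to a form in which it sends some basis vectors $x$ of $M^0$ to distinct basis vectors $x^+$ of $M^1$ and kills the others.

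Call $(x,x^+)$ a \emph{pair} if its \emph{jump} $\deg x^+-\deg x$ exceeds $D$. Let $\theta'$ send $x$ to $x^+$ for each pair and kill all other basis vectors. Then $\theta-\theta'$ has degree at most $D$. We claim that
\begin{equation}\label{eq:pairs}
 \text{the number of pairs is at least }2^{-2u-2}\dim M .
\end{equation}

The number of pairs is the rank of $\theta'$. Let $\mathcal X$ be the set of the original monomials with $(e_{-u-1},e_{-u},\dots,e_{u-1},e_u)=(1,0,\dots,0,1)$. It has $2^{-2u-2}\dim M$ elements, so it suffices to show that $\theta'$ is injective on its span. For $x\in\mathcal X$ put $x^*=C_{-u,u}x$. Then $\deg x^*=\deg x+6u-3>\deg x+D$, by \eqref{eq:u}. For $y\in\mathcal X$ we have $\theta y=\sum_{j=-u}^0\kappa_jC_{j,u}y$. So the coefficient of $x^*$ in $\theta y$ is $\kappa_{-u}$ if $y=x$, and is zero otherwise. Let $v\neq0$ lie in the span of $\mathcal X$, and let $x$ have the largest degree among the monomials that occur in $v$. Then $x^*$ occurs in $\theta v$, and its degree is too large for it to occur in $(\theta-\theta')v$. Hence $\theta'v\ne0$, which proves \eqref{eq:pairs}.

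\medskip\noindent\emph{Step 4: the rank.}
Take the tensor product of the bases found in Step 3, one for each good block, and of the squarefree monomials in the remaining variables. This is a basis of $A$ whose elements of degree at most $s$ span $A_s$. Call one of its elements \emph{active} if, in some good block, its factor belongs to a pair. By \eqref{eq:u} and \eqref{eq:pairs}, the proportion of elements that are not active is at most
\[
 (1-2^{-2u-1})^{R/2}\le\exp\Bigl(-\frac{2^G}{64t^2}\Bigr)\le2^{-G}.
\]

For an active element, consider the blocks in which its factor belongs to a pair. Call the one with the largest jump the \emph{leading} block, breaking ties by a fixed order of the blocks. Replacing a factor by the other member of its pair does not change the leading block. Call an active element $x$ a \emph{source} if its factor in the leading block is the first member of its pair, and let $x^\dagger$ be obtained by replacing that factor by the second member. Exactly half of the active elements are sources, and $\deg x^\dagger>\deg x+D$ for each of them.

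Put $\Theta=\sum_\beta\theta'_\beta$. Let $x$ and $y$ be sources, and suppose that $x^\dagger$ occurs in $\Theta y$. Then $x^\dagger$ is obtained from $y$ by replacing one factor by its partner, so they have the same leading block. In that block $y$ has the first member of a pair and $x^\dagger$ has the second. So this is the factor that was replaced, and $y=x$. The coefficient of $x^\dagger$ in $\Theta x$ is $1$.

By \eqref{eq:decomp}, $\varphi+\lambda$ is the sum of $\Theta$, an operator $\Psi$ of degree at most $D$, and an operator of rank $O(2^{-G}|U|)$. Let $v$ be a nonzero linear combination of sources. Among the sources that occur in $v$, choose $x$ with $\deg x^\dagger$ maximal. Then $x^\dagger$ occurs in $\Theta v$, while $\Psi v$ has degree less than $\deg x^\dagger$. So $\Theta+\Psi$ is injective on the span of the sources, which has dimension at least $\frac12(1-2^{-G})|U|$. This proves \eqref{eq:rank}.
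\qed

\subsection{The roots of the derivative}
We begin with a lemma on random subsets of a sequence of vectors.

\begin{lemma}\label{lem:corank}
Let $v_1,\dots,v_m$ lie in a vector space of dimension $s\geq 1$, and suppose that any $s$ consecutive ones form a basis. Select each $v_i$ independently with probability $\rho$, and let $\Delta$ be the codimension of the span of the selected vectors. Then
\[
 \EE\Delta\le s(1-\rho)^{\lfloor m/s\rfloor}\qquad\text{and}\qquad\PP(\Delta>\EE\Delta+m^{3/4})\le e^{-2\sqrt m}.
\]
\end{lemma}

\begin{proof}
Reveal the selection in groups of $s$ consecutive vectors. If the current span has codimension $j$, then the next group contains $j$ vectors that are independent modulo this span. So the expected codimension after that group is at most $(1-\rho)j$. This gives the first bound. Changing one selection changes $\Delta$ by at most $1$, so the second bound is the bounded differences inequality \cite{McDiarmid}.
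\end{proof}

From now on $f$ is as in Proposition~\ref{prop:general}, $n$ is large, and implied constants may depend on $q$, $\varepsilon$ and $\eta$. Put $d=\lceil\log^2n\rceil$. Call a root $\gamma\in k$ of $f'$ \emph{regular} if
\begin{itemize}
\item its degree exceeds $d$,
\item $f^{[2]}(\gamma)f^{[3]}(\gamma)\ne0$, and
\item it is not a root of $\sigma(f')$ for any automorphism $\sigma\ne1$ of $\FF_q$.
\end{itemize}
Let $Q\in\FF_q[T]$ be the product of $T-\gamma$ over the regular roots. Each of them is a double root of $f'$, so $f'=EQ^2$ with $E$ prime to $Q$. By \eqref{eq:hasse}, the polynomials $E$ and $Q$ do not depend on the coefficients $\zeta_j$ with $4\mid j$.

In the next proof, common roots of large degree are excluded by conditioning on one polynomial and varying the other. This device is due to Poonen \cite{Poonen}; see also \cite{Bazlov}.

\begin{lemma}\label{lem:roots}
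With probability $1-O(n^{-3/5})$, we have $\deg E\le n^{3/4}$ and $\gcd(f,Q)=1$.
\end{lemma}

\begin{proof}
By \ref{cond:atoms}, for $3\le j\le\varepsilon n$ we may write $\zeta_j=\zeta_j'+\delta_j\xi_j$, independently for different $j$. Here $\delta_j\in\{0,1\}$ equals $1$ with probability $2\eta$, and $\xi_j$ is uniform in $\FF_2$ and independent of $(\zeta_j',\delta_j)$. Put
\[
 P=f^{[2]}f^{[3]}\prod_{\sigma\ne1}\bigl(f'+\sigma(f')\bigr).
\]
This polynomial has degree $O(n)$. By \ref{cond:atoms} and \ref{cond:field}, it is zero with probability $O(1/n)$. It does not depend on the $\xi_j$ with $j\equiv1\pmod4$, by \eqref{eq:hasse} and because $\sigma(\xi_j)=\xi_j$.

Condition on everything except $\xi_{4i+1}$, $1\le i\le d$, and let $s=\sum_{i=1}^d\delta_{4i+1}$. The part of $f'$ that is still random is $\sum_{i=1}^d\delta_{4i+1}\xi_{4i+1}T^{4i}$. Let $\gamma\in k$. The $2^s$ possible values of this sum are distinct modulo $(T-\gamma)^{4d+1}$. If $\gamma$ has degree greater than $d$, then they also take distinct values at $\gamma$. We sum over the roots of $P$ and use $\EE2^{-s}=(1-\eta)^d$. It follows that, outside an event of probability $O(1/n+n(1-\eta)^d)$, every common root of $P$ and $f'$ has degree at most $d$ and has multiplicity at most $4d$ in $f'$.

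A root of $f'$ that is not a root of $P$ has multiplicity two, and is regular unless its degree is at most $d$. So, outside the same event, $\deg E$ is at most $4d$ times the number of distinct roots of $f'$ of degree at most $d$.

Let $\gamma\ne0$ have degree $e\le d$. Any $e$ consecutive powers of $\gamma^4$ form a basis of $\FF_2(\gamma)$ over $\FF_2$. By the first bound in Lemma~\ref{lem:corank}, the elements $\gamma^{4i}$ with $\delta_{4i+1}=1$ span this field, except with probability $O(e^{-\sqrt n})$. Hence $\PP(f'(\gamma)=0)\le2^{-e}+O(e^{-\sqrt n})$. So the expected number of distinct roots of $f'$ of degree at most $d$ is $O(d)$. By Markov's inequality, this number exceeds $n^{2/3}$ with probability $O(dn^{-2/3})$. As $4dn^{2/3}\le n^{3/4}$, the first assertion follows.

Finally, $Q$ does not depend on the $\xi_{4i}$, and its roots have degree greater than $d$. Conditioning on everything except $\xi_{4i}$, $1\le i\le d$, we find as above that $f$ vanishes at a root of $Q$ with probability at most $n(1-\eta)^d$.
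\end{proof}

\subsection{Proof of Proposition~\ref{prop:general}}\label{sec:proofgeneral}
We use the randomness that comes from exchanging two coefficients, since this preserves $\WW$. Put $m=\lfloor\varepsilon n/16\rfloor-1$. For $1\le i\le m$, the pair $(\zeta_{16i},\zeta_{16i+8})$ takes each of the values $(a,a+1)$ and $(a+1,a)$ with probability at least $\eta^2$. So, independently for different $i$, we may write
\[
 (\zeta_{16i},\zeta_{16i+8})=(\zeta'_{16i},\zeta'_{16i+8})+\delta_i\xi_i\,(1,1).
\]
Now $\delta_i\in\{0,1\}$ equals $1$ with probability $2\eta^2$, the first pair on the right is $(a,a+1)$ whenever $\delta_i=1$, and $\xi_i$ is uniform in $\FF_2$ and independent of the other variables on the right. Then
\[
 f=f_0+g^8,\qquad g=(1+T)\sum_{i=1}^m\delta_i\xi_iT^{2i},
\]
where $f_0$ does not depend on the $\xi_i$. The polynomials $f$ and $f_0$ have the same multiset of coefficients and the same derivatives \eqref{eq:hasse}.

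Let $\GG$ be the $\sigma$-algebra generated by $f_0$, the $\delta_i$, and $g\bmod E$. Then $\WW\in\GG$. Conditionally on $\GG$, the polynomial $g$ is uniform on an affine subspace $U$ of
\[
 U_0=\operatorname{span}_{\FF_2}\{(1+T)T^{2i}:\delta_i=1\},
\]
of codimension at most $r\deg E$. Define $K$ and $\kappa$ as in Lemma~\ref{lem:formula}, and let $\ell(g)\in K$ be the class of $f_0+g^8$. That lemma gives
\begin{equation}\label{eq:conditional}
 \bigl|\EE(\mu(f)\mid\GG)\bigr|\le\frac1{|U|}\Bigl|\sum_{g\in U}(-1)^{\Tr(\kappa/\ell(g))}\Bigr|+2\,\PP\bigl(\gcd(f,Q)\ne1\mid\GG\bigr).
\end{equation}

Suppose that $\deg E\le n^{3/4}$. Then $N=r\deg Q\asymp n$. Since the roots of $Q$ are regular, $\kappa$ is a unit and each factor of $K$ has degree greater than $d\ge3\log_2N$. Let $G=\lfloor c_1\sqrt{\log n}\rfloor$, with $c_1>0$ to be chosen, and let $Y\subseteq Z$ be the set provided by Proposition~\ref{prop:kloosterman}. It is determined by $Q$, so it is independent of the $\delta_i$.

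The elements $z(T)$, $z\in Z$, are distinct. Indeed, suppose that $z(T)=z'(T)$. After composing both maps with an automorphism of $k$, we may assume that $z$ is the identity on $\FF_q$. Then $z(T)$ is a regular root of $f'$. It is also a root of $\sigma(f')$, where $\sigma$ is the restriction of $z'$ to $\FF_q$. So $\sigma=1$ and $z=z'$. Moreover $z(T)\ne0,1$, since its degree exceeds $d$.

The values of the linear parts of the functions $z\circ\ell$, $z\in Y$, at $(1+T)T^{2i}$ form the vector
\[
 v_i=\bigl((1+z(T)^8)\,z(T)^{16i}\bigr)_{z\in Y}\in k^Y .
\]
By the Vandermonde determinant, any $|Y|$ consecutive vectors $v_i$ form a basis of $k^Y$. Apply Lemma~\ref{lem:corank}. Outside an event of probability at most $e^{-2\sqrt m}$, the linear parts of these functions on $U$ span a space of dimension at least
\[
 |Y|-N(1-2\eta^2)^{\lfloor m/|Y|\rfloor}-m^{3/4}-rn^{3/4}.
\]
We have $m/|Y|\gg c_1^{-1}\sqrt{\log n}$, with an implied constant independent of $c_1$. So if $c_1$ is small enough in terms of $q$, $\varepsilon$ and $\eta$, this dimension is at least $|Y|-2^{-3G}N$. By Proposition~\ref{prop:kloosterman}, the first term on the right of \eqref{eq:conditional} is then $O(2^{-G})$.

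Multiply \eqref{eq:conditional} by $\mathbf 1_\WW$ and take expectations. By Lemma~\ref{lem:roots}, the excluded events and the second term contribute $O(n^{-3/5})$. The rest contributes $O(2^{-G}\PP(\WW))$, which proves \eqref{eq:general}.
\qed

\section{Proof of the main theorems}\label{sec:main}
\subsection{Reduction to odd degree}\label{sec:odd}
We may assume throughout that $n$ is large. Suppose that $n$ is even, and condition on $\zeta_0$ and $\zeta_1$. If both vanish, then $\mu(f)=0$. If $\zeta_0\ne0$, then $\mu(f)=-\mu(Tf)$. If $\zeta_0=0\ne\zeta_1$, then $\mu(f)=-\mu(f/T)$. The polynomials $Tf$ and $f/T$ have odd degree. Their coefficients of index at least $3$ are coefficients of $f$ that the conditioning does not affect, and the multiset of their coefficients determines that of $f$.

In each proof below, the verification of \ref{cond:atoms} and \ref{cond:field} applies equally to $f$, $Tf$ and $f/T$. Averaging over $\zeta_0$ and $\zeta_1$, we therefore obtain \eqref{eq:general} for both parities of $n$.

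\subsection{Proof of Theorem~\ref{thm:digits}}
By assumption, the degree $s$ of $\FF_q$ over the subfield generated by $S$ is odd. An irreducible polynomial of degree $e$ over that subfield has $\gcd(e,s)$ factors over $\FF_q$, and this number is odd. So $\mu(f)$ is the same over both fields, and we may assume that $S$ generates $\FF_q$.

Choose distinct $s_0,s_1\in S$, put $\lambda=s_0+s_1$, and replace $f$ by $f/\lambda$. Then \ref{cond:atoms} holds with $a=s_0/\lambda$, $\varepsilon=1/2$ and $\eta=\min(\nu(s_0),\nu(s_1))$. The leading coefficient is $1/\lambda$, and after the reduction in \S\ref{sec:odd} its index is odd. Outside an event of exponentially small probability, every element of $S/\lambda$ also occurs as a coefficient of odd index. These elements, together with $1/\lambda$, generate $\FF_q$. So \ref{cond:field} holds, and the theorem is \eqref{eq:general} with $\WW$ the whole probability space.
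\qed

\subsection{Proof of Theorem~\ref{thm:weight}}
Let $q=2$, and let each non-leading coefficient equal $1$ with probability $w/n$, independently. Then \ref{cond:atoms} holds with $\varepsilon=1/2$ and $\eta=\delta$, and \ref{cond:field} is vacuous. Let $\WW$ be the event that $f\in\mathcal B_{n,w}$. Conditionally on $\WW$, the polynomial $f$ is uniform in $\mathcal B_{n,w}$, and $\PP(\WW)\gg n^{-1/2}$ by Stirling's formula. Dividing \eqref{eq:general} by $\PP(\WW)$, we find that the mean of $\mu$ on $\mathcal B_{n,w}$ is $O(e^{-c\sqrt{\log n}}+n^{-1/10})$.
\qed

\subsection{Proof of Theorem~\ref{thm:intervals}}
Let $f=f_0+g$, with $g$ uniform among the polynomials of degree less than $h$. The coefficients of $f$ of index less than $h$ are independent and uniform in $\FF_q$, and the others are constant. So \ref{cond:atoms} holds with $\eta=1/q$ and with $\varepsilon/2$ in place of $\varepsilon$. An automorphism $\sigma\ne1$ fixes a uniform element of $\FF_q$ with probability at most $1/2$, so \ref{cond:field} holds too. The theorem is \eqref{eq:general} with $\WW$ the whole probability space.
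\qed

\end{document}
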